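# Bounded gaps and Lehmer's problem for modular forms on non-arithmetic Fuchsian groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Serre asked how long the gaps in the Fourier expansion of a modular form on a Fuchsian group can be. We show that the gaps are bounded, and that 100% of the coefficients allowed by symmetry are non-zero, on every non-arithmetic lattice satisfying a condition on denominators. The condition holds for all non-arithmetic triangle groups and lattice Veech groups. For these, only $O((\log x)^4)$ of the allowed coefficients up to $x$ vanish, and only finitely many of prime index. For almost every lattice, every non-zero form has only finitely many vanishing coefficients. The proofs are $p$-adic.

## § 1. Introduction

Let $\Gamma\subset SL(2,\mathbb R)$ be a lattice with a cusp at $\infty$, whose stabilizer is generated by $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and possibly $-1$. Let
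$$f(z)=\sum_{n\ge0}\lambda_f(n)q^n,\qquad q=e(z)=e^{2\pi iz},$$
be a non-zero holomorphic modular form of integral weight $k\ge1$ on $\Gamma$. Serre [20] proved that non-CM newforms of weight at least $2$ are not lacunary. He then asked for bounds on
$$i_f(n)=\max\{l\ge0\mid \lambda_f(n+j)=0\text{ for }0<j\le l\},$$
and for analogous results on other Fuchsian groups. The strong form of the problem is to prove
$$|\{n\mid x<n\le x+y,\ \lambda_f(n)\ne0\}|\gg y \tag{1.1}$$
with $y$ as small as possible. Behind both questions stands Lehmer's conjecture that $\tau(n)$ never vanishes.

For newforms, Balog and Ono [1] obtained $y=x^{17/41+\varepsilon}$, and Kowalski, Robert and Wu [11] obtained $y=x^{7/17+\varepsilon}$. In level one, Das and Ganguly [6] proved $i_f(n)\ll n^{1/4}$. The expected exponent is $\varepsilon$. These arguments rest on multiplicativity, which is not available on a non-arithmetic group. For cusp forms on such groups, [11, Prop. 2] deduces $i_f(n)\ll n^{2/3}$ from work of Good. We know of no earlier result on their lacunarity.

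We prove that for a large class of non-arithmetic groups, (1.1) holds with $y$ *constant*, so that $i_f(n)\ll1$. We also obtain statements close to Lehmer's conjecture. The results are in § 3. They do not improve the exponent for congruence forms. We expect the class to contain every non-arithmetic lattice, but we do not prove this.

The substitute for multiplicativity is the presence of denominators. These have been studied for triangle groups by Wolfart [24] and in [7], [15], and for Teichmüller curves by Möller and Zagier [14]. Our main new tool, Proposition 1, says that if the canonical coordinate $q$ is not $p$-integral, then its logarithmic derivative converges on a larger $p$-adic disc than $q$ does. This yields recurrences of finite order for $\lambda_f(n)$, with coefficients that are $p$-adic analytic in $n$.

Several ideas are borrowed. The proof of Proposition 1 is modelled on the Frobenius antecedents of Christol and Dwork [4] and on the canonical subgroup [10]. The finiteness argument in § 6 is in the spirit of Robba [19], and the use of Szemerédi's theorem there follows Bézivin [3]. In § 7 we combine Skolem's method with the Hilbert modular coordinates of [14]. Ratner's theorem is applied as in Vatsal's work [23].

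**Notation.** We write $\theta=t\,d/dt$, and $[t^n]g$ or $g_n$ for the coefficients of a power series $g$. A complex series is *of finite type* if its coefficients lie in a finitely generated subring of $\mathbb C$.

The letter $K$ denotes a complete, algebraically closed non-archimedean field with $|p|=1/p$, and $\pi\in K$ satisfies $\pi^{p-1}=-p$ (in $2\pi i$ it has its usual meaning). For $g\in K[[t]]$ put $\|g\|_r=\sup|g_n|r^n$; this is log-convex in $\log r$. The set
$$\mathcal U_r=\{u\mid u(0)=1,\ \|u\|_r\le1\}$$
is a group, stable under $\mathbb Z_p$-powers. It contains $e^g$ if $g(0)=0$ and $\|g\|_r\le|\pi|$. Substitutions $t\mapsto tu(t)$ with $u\in\mathcal U_r$ form a group and preserve $\|\cdot\|_r$.

## § 2. Algebraic preliminaries

We begin with a standard extension of Eisenstein's theorem.

**Lemma 2.1.** *Let $\Phi\in\mathbb C[[t,y_1,\dots,y_g]]^g$ be of finite type. Let $Y\in t\,\mathbb C[[t]]^g$ satisfy $\Phi(t,Y)=0$ and $\det\Phi_y(t,Y)\neq0$. Then $Y$ is of finite type. In particular, algebraic power series are of finite type.*

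*Proof.* Let $\delta$ be the order of the determinant. Write $Y=Y^0+t^{\delta+1}Z$ with $\deg Y^0\le\delta$. Expand $\Phi$ at $Y^0$, multiply by the adjugate of $\Phi_y(t,Y^0)$ and divide by $t^{2\delta+1}$. This gives
$$\epsilon(t)Z=C(t)+t\Psi(t,Z),\qquad \epsilon(0)\ne0, \tag{2.1}$$
where $\epsilon$, $C$ and $\Psi$ have coefficients in a finitely generated ring $A$, and $\Psi\in A[Z][[t]]^g$. By recursion, $Z$ has coefficients in $A[1/\epsilon(0)]$. $\square$

Let $t$ be a modular function for $\Gamma$ with $t=q+O(q^2)$. Define power series in $t$ by
$$q=tu=te^{h},\qquad w=1+\theta h,\qquad F=w^{-1/2},\qquad Q=\theta^2F/F. \tag{2.2}$$
Then $F$ and $F\log q$ solve the uniformizing equation $\theta^2y=Qy$, and their Wronskian is $F^2w=1$. Write $f=\rho(t)F^k$ and $G=\rho F^{k-2}$.

**Lemma 2.2.** *The series $Q$ and $\rho$ are algebraic, and*
$$\lambda_f(n)=[t^n]\,Ge^{-nh}. \tag{2.3}$$
*Moreover, $u$ is of finite type if and only if the Fourier expansion of every modular form on $\Gamma$ is.*

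*Proof.* The function $-2Q$ is the Schwarzian derivative of $z$ with respect to $\log t$, so it is a modular function. Since $F^2=(q\,dt/dq)/t$ has weight $2$, the function $\rho^2$ is modular too. Formula (2.3) is the residue of $fq^{-n}dq/q$ computed in the coordinate $t$. It gives one implication in the last assertion. The other holds because $t$ is a quotient of two holomorphic forms. $\square$

**Lemma 2.3.** *Let $A\subset\mathbb C$ be a finitely generated ring, and $E$ a number field inside its fraction field. For all but finitely many primes $\mathfrak p$ of $E$, the $\mathfrak p$-adic absolute value extends to this fraction field with $|A|\le1$. If $A$ is large enough in terms of $f$, the extensions can be chosen so that*
$$|\lambda_f(n)|\ge(2n)^{-Cn}\quad\text{whenever }n\ge1,\ \lambda_f(n)\ne0, \tag{2.4}$$
*with $C$ independent of $n$ and $\mathfrak p$.*

*Proof.* By Noether normalization there are algebraically independent $x_1,\dots,x_e\in A$ and an integer $N\ge1$ such that $N$ times each generator of $A$ is integral over $\mathbb Z[x]$. For $\mathfrak p\nmid N$, take any extension of the Gauss norm of $E(x)$.

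For an algebraic series, (2.1) is a polynomial equation. By the method of majorants, $Q_n$ and $\rho_n$ are therefore integer polynomials in finitely many fixed numbers, of degree $O(n)$ and length $e^{O(n)}$. Put these numbers in $A$. By (2.3) and the recurrence $n^2F_n=\sum_{i\ge1}Q_iF_{n-i}$, the number $n!^4\lambda_f(n)$ is such a polynomial, of degree $O(n)$ and length $(2n)^{O(n)}$.

After multiplication by $N^{O(n)}$ it is integral over $\mathbb Z[x]$. Its norm is a non-zero element of $\mathbb Z[x]$, of size $(2n)^{O(n)}$ on the complex unit torus, and so has coefficients of that size. Hence the Gauss norm of this element is at least $(2n)^{-O(n)}$. It is also at most $|\lambda_f(n)|$. $\square$

Now let $\Gamma$ be non-arithmetic. By Margulis [12, Ch. IX] its commensurator is discrete, so the translations in it form a group $W^{-1}\mathbb Z$ for an integer $W\ge1$. Each partial series
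$$f_a=\sum_{n\equiv a\ (W)}\lambda_f(n)q^n$$
is modular on a subgroup of finite index in $\Gamma$, and may be zero. Put
$$\mathcal N_f=\{n\ge1\mid f_n\ne0\},\qquad \mathcal Z_f=\{n\in\mathcal N_f\mid\lambda_f(n)=0\}.$$
The set $\mathcal N_f$ is a union of classes modulo $W$, of density $d_f\ge1/W$. The next lemma says that no other progressions of zeros occur.

**Lemma 2.4.** *Let $a\in\mathcal N_f$ and $M\ge1$. Then $\lambda_f(n)\ne0$ for some $n\equiv a\pmod M$.*

*Proof.* We may assume $M=sW$. If the assertion fails, then
$$\sum_{0\le j<s}e(-aj/M)f_a(z+j/M)=0.$$
Lift the terms to functions $\phi_j$ on $\Gamma_j\backslash S$, where $S=SL(2,\mathbb R)$. By the definition of $W$, the lattices $\Gamma_j$ are pairwise incommensurable.

By Ratner's theorem [18], the closure of the diagonal orbit of $S$ in $\prod\Gamma_j\backslash S$ is the orbit of a closed connected group $H$, in which $H\cap\prod\Gamma_j$ is a lattice. The Lie algebra of $H$ is $\mathfrak{sl}_2\otimes V$ for a unital subalgebra $V\subset\mathbb R^s$. Thus $H$ is a product of diagonals, and incommensurability forces $H=S^s$. Hence $\sum\phi_j(g_j)=0$ for independent $g_j$, so each $\phi_j$ is constant. As $k\ne0$, this gives $f_a=0$, a contradiction. $\square$

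## § 3. Non-vanishing on non-arithmetic groups

Consider the following condition on $\Gamma$.

**(D)** *Some modular form on $\Gamma$ has a Fourier expansion which is not of finite type.*

**Theorem 1.** *Let $\Gamma$ be non-arithmetic and satisfy* (D). *For every non-zero modular form $f$ on $\Gamma$ we have*
$$|\{n\mid x<n\le x+y,\ \lambda_f(n)\ne0\}|=(d_f+o(1))\,y\qquad(y\to\infty),$$
*uniformly in $x\ge0$. In particular, $i_f(n)\ll_f1$.*

This is false for congruence groups. An elliptic curve over $\mathbb Q$ has infinitely many supersingular primes [8], so its newform has unbounded gaps by the Chinese remainder theorem.

We say that $\Gamma$ has a *modular embedding* if there are a totally real field $L$ of degree $g$, a homomorphism $\iota$ from a subgroup of finite index in $\Gamma$ to $SL(2,\mathcal O_L)$, and an $\iota$-equivariant holomorphic map $\varphi:\mathbb H\to\mathbb H^g$ whose first component is a Möbius transformation. All triangle groups with a cusp have one [5], and so do all Veech groups that are lattices [13].

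**Theorem 2.** *Let $\Gamma$ be non-arithmetic with a modular embedding. Then $\Gamma$ satisfies* (D). *For every non-zero modular form $f$ on $\Gamma$:*

(i) *there is a set $\mathcal P$ of primes of positive density such that, for each $p\in\mathcal P$, only finitely many elements of $\mathcal Z_f$ are prime to $p$;*

(ii) *$|\mathcal Z_f\cap[1,x]|\ll_f(\log x)^4$ for $x\ge2$.*

The Hecke group $G_m$ is generated by $z\mapsto z+1$ and $z\mapsto-1/(\omega^2z)$, where $\omega=e(1/2m)+e(-1/2m)$. It is non-arithmetic for $m=5$ and $m\ge7$. Shimizu's inequality gives $W\le\omega<2$, so $W=1$.

**Corollary 1.** *Let $f\neq0$ be a modular form on $G_m$, where $m=5$ or $m\ge7$. Then $\lambda_f(\ell)=0$ for only finitely many primes $\ell$, and $\lambda_f(n)=0$ for only $O((\log x)^4)$ integers $n\le x$.*

For a typical lattice, the analogue of Lehmer's conjecture holds up to finitely many exceptions.

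**Theorem 3.** *Fix a signature of genus $g$ with $\nu$ cusps and elliptic points in all, including at least one cusp, and with $2g+\nu\ge4$. For all lattices $\Gamma\ni-1$ outside a set of measure zero in the Teichmüller space, every non-zero modular form on $\Gamma$ has only finitely many vanishing Fourier coefficients.*

**Remark 1.** The exceptional set in Theorem 3 does not depend on $f$. Finitely many zeros must be allowed, since a space of dimension $d$ contains a non-zero form with any $d-1$ prescribed zeros.

**Remark 2.** If (D) fails, then $F$ is of finite type, and the uniformizing equation is globally nilpotent. The Bombieri–Dwork conjecture suggests that it then comes from geometry, so that $\Gamma$ has a modular embedding and is arithmetic by Theorem 2. This is why we expect (D) for all non-arithmetic lattices. The expectation is not used below.

## § 4. Two results on $p$-adic power series

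Here $u\in1+tK[[t]]$ is arbitrary, and $h,w,F,Q$ are defined by (2.2).

**Proposition 1.** *Let $p\ge5$. Suppose that $\|Q\|_1\le1$ and that $u\in\mathcal U_R$ for some $0<R<1$. Then $w\in\mathcal U_{R'}$ for some $R'>R$.*

Let $T_r$ be the Banach algebra of series $g$ with $|g_n|r^n\to0$.

**Proposition 2.** *Let $G,h\in T_r$ with $h(0)=0$ and $e^h\notin\mathcal U_r$. Put $\lambda(n)=[t^n]Ge^{-nh}$. Suppose $\lambda$ vanishes on a set $Z$ of positive integers prime to $p$, of positive upper Banach density. Then $\lambda$ vanishes on a whole residue class which meets $Z$.*

*Proof of Theorem 1.* Choose a normal finitely generated ring $A$ containing the coefficients of $Q$ and $\rho$. The coefficients of $u$ lie in $A\otimes\mathbb Q$. By (D) and Lemma 2.2, they do not all lie in any one ring $A[1/N]$. By normality there are arbitrarily large primes $p$, and height one primes of $A$ above them, for whose absolute values $u\notin\mathcal U_1$. Fix one with $p\ge5$.

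We have $\|Q\|_1\le1$, so $|F_n|\le|n!|^{-2}$. Hence $u\in\mathcal U_R$ for small $R>0$. Take $R<1$ maximal, and take $R'\le1$ as in Proposition 1. For $R<r<R'$ we have $G,h\in T_r$ and $u\notin\mathcal U_r$.

By Proposition 2 and Lemma 2.4, the elements of $\mathcal Z_f$ prime to $p$ have upper Banach density zero. So $\mathcal Z_f$ has upper Banach density at most $1/p$. Now let $p\to\infty$. $\square$

## § 5. Proof of Proposition 1

We take the quotient by $q\mapsto\zeta q$, where $\zeta^p=1$. Regard $t$ as a series in $q$, and put
$$q_1=q^p,\qquad t_1=\prod_{\zeta^p=1}t(\zeta q)=q_1+O(q_1^2),\qquad \ell=\frac1p\,\theta\log t_1.$$
Let $w_1,F_1,Q_1\in K[[t_1]]$ be attached to the pair $(q_1,t_1)$ by (2.2). In this section, subscripts on these letters count such quotients.

**Lemma 5.1.** *We have $w=\ell\,w_1(t_1)$. If $\|Q\|_r\le1$, then $t_1\in t^p\,\mathcal U_r$, $\ell\in\mathcal U_r$ and $\|Q_1\|_{r^p}\le p^2$.*

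*Proof.* The chain rule gives the first assertion, together with
$$Q=\ell^{1/2}\theta^2(\ell^{-1/2})+p^2\ell^2Q_1(t_1). \tag{5.1}$$

Fix $s<r$. Since $Q(0)=0$, we have $\epsilon:=\max(\|Q\|_s,1/p)<1$. Define
$$\nabla(a,b)=(\theta a+Qb,\ a+\theta b),\qquad (a_n,b_n)=\nabla(\nabla-1)\cdots(\nabla-n+1)(1,0).$$
Every solution of $\theta^2y=Qy$ has the Taylor expansion $y(xt)=\sum(a_ny+b_n\theta y)(x-1)^n/n!$. Applying this to $F$ and $F\log q$ gives
$$B(x,t):=\sum_{n\ge1}b_n(t)\frac{(x-1)^n}{n!}=F(t)F(xt)\big(\log x+h(xt)-h(t)\big). \tag{5.2}$$

Modulo series of norm at most $\epsilon$ we have $\nabla\equiv\theta+N$, where $N(a,b)=(0,a)$. So $b_n\equiv(-1)^{n-1}(n-1)!$, its value when $Q=0$. Also, a product of $p$ consecutive factors $\nabla-i$ is congruent to $\nabla^p-\nabla\equiv-N$. As $N^2=0$, it follows that $\|b_n\|_s\to0$. Since $|\pi^{n-1}/n!|\le1$, we get
$$\pi^{-1}B(1+\pi y,t)=y-y^p+E(y),$$
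where the coefficients of $E$ have norm less than $1$ and tend to $0$.

For $a=0,\dots,p-1$, the contraction $y\mapsto y^p-E(y)$ has a fixed point $y_a(t)$ with $\|y_a-a\|_s<1$. Put $x_a=1+\pi y_a$. By (5.2), the numbers $\zeta_a=x_a(0)$ are the $p$-th roots of unity, and $q(x_at)=\zeta_aq(t)$. Therefore
$$t_1=t^p\prod_ax_a\in t^p\,\mathcal U_s.$$

Let $0<|\tau|<s$. The equation $t_1(t)=t_1(\tau)$ has exactly $p$ roots in $|t|<s$, counted with multiplicity. The points $x_a(\tau)\tau$ are $p$ distinct roots, so all roots are simple. Thus $\ell$ has no zero in $|t|<s$, and its Newton polygon shows that $\ell\in\mathcal U_s$. Now let $s\to r$.

Finally, (5.1) gives $\|Q_1(t_1(t))\|_r\le p^2$. As $t_1\in t^p\,\mathcal U_r$, comparing the coefficients of $t^{pn}$ by induction on $n$ gives $\|Q_1\|_{r^p}\le p^2$. $\square$

Iterating, we obtain $q_j,t_j,w_j,Q_j,\ell_j$ for $j\ge0$. Put $R_j=R^{p^j}$.

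**Lemma 5.2.** *Under the hypotheses of Proposition 1 we have $\|Q_j\|_{R_j}\le p^{-\eta_j}$, where $\eta_j>0$ for all $j$ and $\eta_j=1$ for large $j$.*

*Proof.* Put $\epsilon=\max(R,1/p)$. We have $F\in\mathcal U_R$ and $\|\theta^2F\|_R\le\|Q\|_R\le R$. Treating indices divisible by $p$ separately, we get $\|\theta F\|_R\le\epsilon$. Write
$$F^2=\frac{d\log t}{d\log q}=1+\sum_{n\ge1}v(n)q^n.$$
The derivative of this series with respect to $\log q$ is $2F^3\theta F$. So $|v(n)|R^n\le\epsilon$ for $p\nmid n$.

Next write $t/q=\prod_{m\ge1}(1-c_mq^m)$, where $|c_m|R^m\le1$. Then
$$v(n)=-\sum_{m\mid n}m\,c_m^{n/m}.$$
By induction, $|c_m|R^m\le\epsilon$ for $p\nmid m$. The same formula then gives
$$|v(n)|R^n\le\max(\epsilon^{p^j},1/p)\qquad(p^j\mid n).$$
Now $w_j^{-1}=1+\sum_{n\ge1} v(p^jn)q_j^n$ and $t_j/q_j\in\mathcal U_{R_j}$. Hence $w_j^{-1/2}-1$, and with it $Q_j$, has norm at most $\max(\epsilon^{p^j},1/p)$ at radius $R_j$. $\square$

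We can now prove Proposition 1. We construct numbers $\sigma_j>0$ such that $Q_j$ has norm at most $1$ at radius $R_jp^{\sigma_j}$, starting from $Rp^{\sigma_0}=1$.

By Lemma 5.1, $Q_{j+1}$ has norm at most $p^2$ at radius $R_{j+1}p^{p\sigma_j}$. We may therefore take
$$\sigma_{j+1}=\max\Big(\frac{\eta_{j+1}}{\eta_{j+1}+2}\,p\sigma_j,\ \ p\sigma_j-2\Big).$$
The first value is admissible by Lemma 5.2 and log-convexity. The second is admissible because $Q_{j+1}(0)=0$.

For large $j$ we have $\sigma_{j+1}\ge p\sigma_j/3$. As $p\ge5$, eventually $\sigma_j>1$, and from then on $\sigma_{j+1}-1\ge p(\sigma_j-1)$. So there is $\delta>0$ with $\sigma_j\ge\delta p^j$ for all $j$.

Put $R'=Rp^\delta$. By Lemma 5.1, each $\ell_j(t_j(t))$ lies in $\mathcal U_{R'}$. So does the $t$-adically convergent product $w=\prod_{j\ge0}\ell_j(t_j)$. $\square$

## § 6. Proof of Proposition 2

Put $u=e^h$, $q=tu$ and $I_n(g)=[t^n]gu^{-n}$ for $n\in\mathbb Z$. Define polynomials $H_l(x)\in T_r[x]$ by
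$$s^{-x}\big(u(st)/u(t)\big)^{-x}=\sum_{l\ge0}H_l(x)(s-1)^l.$$
Let $D_l=\binom{-\theta}{l}$, an operator of norm at most $1$ on $T_r$. Expanding the identity $s^{-n}[t^n]y(t)u(st)^{-n}=[t^n]y(t/s)u(t)^{-n}$ at $s=1$ gives
$$I_n\big(H_l(n)y-D_ly\big)=0\qquad(y\in T_r). \tag{6.1}$$

**Lemma 6.1.** *Let $x_0\in\mathbb Z_p^\times$. There are an integer $d\ge0$ and a closed disc $\Delta$ about $x_0$, with ring of analytic functions $\mathcal A$, having the following property. For every $g\in T_r$ there are $\phi_0,\dots,\phi_{d-1}\in\mathcal A$ such that*
$$I_n(g)=\sum_{0\le i<d}\phi_i(n)I_n(t^i)\qquad(n\in\mathbb Z\cap\Delta).$$

*Proof.* We first show that $\|H_l(x_0)\|_r>1$ for some $l$. Suppose not. The coefficient of $t^m$ in $(u(st)/u(t))^{-x_0}$ is a polynomial in $s-1$. Since $s^{x_0}\in\mathbb Z_p[[s-1]]$, its coefficients are bounded by $r^{-m}$. Setting $s=0$ gives $u^{x_0}\in\mathcal U_r$. Hence $u\in\mathcal U_r$, contrary to hypothesis.

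Fix such an $l$, and let $d$ be the Weierstrass degree of $H=H_l(x_0)$. Let $P$ range over polynomials of degree less than $d$. By Weierstrass division, $(y,P)\mapsto Hy+P$ is an isometry onto $T_r$ for the norm $\max(\|H\|_r\|y\|_r,\|P\|_r)$. Since $\|H\|_r>1$, the map
$$(y,P)\longmapsto H_l(x)y-D_ly+P$$
is invertible at $x=x_0$. It is polynomial in $x$, so its inverse is a convergent power series on a disc about $x_0$. Apply the inverse to $g$ and use (6.1). $\square$

Finitely many such discs cover $\mathbb Z_p^\times$. So we may assume that $Z$ lies in one class modulo $p^e$ contained in $\Delta$, with $e$ so large that $u^{p^e}\in T_r$.

For a suitable fixed length, infinitely many disjoint intervals of that length contain a progression of $d+2$ elements of $Z$, by Szemerédi's theorem [21]. Hence there are a positive multiple $M$ of $p^e$ and a class $\mathcal C$ modulo $M$ such that $n,n-M,\dots,n-dM\in Z$ for infinitely many $n\in\mathcal C$.

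We have $\lambda(n-iM)=I_n(Gq^{iM})$. By Lemma 6.1 there are vectors $V_i\in\mathcal A^d$ with
$$\lambda(n-iM)=V_i(n)\cdot\big(I_n(1),\dots,I_n(t^{d-1})\big)\qquad(n\in\mathcal C,\ i\ge0).$$
There is a relation $\sum_{i_0\le i\le d}P_iV_i=0$ over $\mathcal A$ with $P_{i_0}\ne0$. The function $P_{i_0}$ has finitely many zeros. So, far enough along $\mathcal C$, each value of $\lambda$ is a linear combination of the $d$ preceding ones. It follows that $\lambda(n)=0$ for all large $n\in\mathcal C$.

Since $\mathcal A$ is noetherian, some $V_j$ lies in $\sum_{i<j}\mathcal AV_i$. Thus each value of $\lambda$ on $\mathcal C$ is also a linear combination of the $j$ following ones. Hence $\lambda$ vanishes on all of $\mathcal C$. $\square$

## § 7. Proof of Theorem 2

Here one monomial of $h$ will dominate, and the recurrence can be solved explicitly. Suppose that $p\mid d$ and
$$h=ct^d+h^*,\qquad e^{h^*}\in\mathcal U_R,\qquad\|G\|_R\le1,\qquad \Lambda:=|c|R^d>1. \tag{7.1}$$
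Put $b_i(x)=[t^i]Ge^{-xh^*}$. Let $n=a+jd$ with $0\le a<d$, $j\ge0$ and $p\nmid a$. Expanding $\exp(-nct^d)$ gives
$$[t^n]Ge^{-nh}=\frac{(-nc)^j}{j!}\,\Phi_a(j),\qquad \Phi_a(j)=\sum_{s\ge0}b_{a+sd}(n)\frac{j(j-1)\cdots(j-s+1)}{(-nc)^s}. \tag{7.2}$$
The term of index $s$ has absolute value at most $R^{-a}\Lambda^{-s}$.

We may replace $\Gamma$ by a subgroup of finite index and rescale $z$, since this multiplies $\mathcal Z_f$ by a fixed integer. We may also conjugate $\iota$ by $SL(2,L)$. So assume that $\iota(\Gamma)$ lies in a principal congruence subgroup $\Gamma_L$ acting freely on $\mathbb H^g$, and that $z\mapsto z+1$ maps to translation by some $\mu\in L^\times$. Let $\sigma_1,\dots,\sigma_g$ be the embeddings of $L$, and identify $L$ with $\sigma_1(L)$.

**Lemma 7.1.** *Let $\alpha_1=1,\alpha_2,\dots,\alpha_g$ be a basis of $L$. Then*
$$h=\sum_i\alpha_i\log Y_i,$$
*where the $Y_i\in1+t\,\mathbb C[[t]]$ are of finite type, and $Y_i\ne1$ for some $i\ge2$.*

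*Proof.* Put $\mu_j=\sigma_j(\mu)$. The function $e(\varphi_j/|\mu_j|)$ is bounded and non-vanishing on $0<|q|<1$, with winding number $\operatorname{sgn}\mu_j$. Hence $\mu_j>0$ and
$$2\pi i\varphi_j=\mu_j(\log t+\eta_j(t))+\text{const},$$
with $\eta_j$ holomorphic, $\eta_j(0)=0$ and $\eta_1=h$.

The $\eta_j$ are not all equal. Otherwise every $\varphi_j$ would be affine, so every $\sigma_j\iota(\gamma)$ would be conjugate to $\gamma$ in $PGL(2,\mathbb C)$. Then $(\operatorname{tr}\gamma)^2\in\mathbb Z$ for all $\gamma\in\Gamma$, and $\Gamma$ would be arithmetic by Takeuchi's criterion [22].

For $\nu\in L$ put $Y_\nu=\exp\sum_j\sigma_j(\nu)\eta_j$. We claim that $Y_\nu$ is of finite type. We use two classical facts about Hilbert modular forms on $\Gamma_L$ (see [17]). First, the Fourier coefficients of each form lie in a finitely generated ring. Second, there are forms $S_0,\dots,S_g$ of equal weight such that $S_0\ne0$, and the $S_i/S_0$ are local coordinates, at a given point $\varphi(z_0)$.

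The functions $r_i=(S_i/S_0)\circ\varphi$ are $\Gamma$-invariant. They are meromorphic at the cusps, since $\varphi$ has an expansion as above at each cusp. So they are algebraic in $t$.

The Fourier expansions of the $S_i$ run over $0$ and the totally positive elements $\nu$ of a lattice, with basis $\nu_1,\dots,\nu_g$ say. The term of index $\nu$ pulls back to a constant multiple of $t^{\operatorname{Tr}(\mu\nu)}Y_{\mu\nu}$, and each trace occurs finitely often. Hence
$$S_i\circ\varphi=\widetilde S_i(t,Y_{\mu\nu_1},\dots,Y_{\mu\nu_g}),$$
where $\widetilde S_i\in\mathbb C[y_1^{\pm1},\dots,y_g^{\pm1}][[t]]$ is of finite type. For fixed small $t\neq0$, the $y_l$ are local coordinates on $\mathbb H^g$. So the system $\widetilde S_i(t,y)=r_i(t)\widetilde S_0(t,y)$, $1\le i\le g$, has non-zero Jacobian along this solution. After clearing poles, Lemma 2.1 applies in the variables $y_l-1$. It proves the claim for the $\mu\nu_l$, and taking products and roots proves it for all $\nu$.

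Finally, let $Y_1,\dots,Y_g$ be the series attached to the basis dual to $(\alpha_i)$ under the trace form. Then $\eta_j=\sum_i\sigma_j(\alpha_i)\log Y_i$, and the lemma follows. $\square$

**Lemma 7.2.** *There are $m\ge1$ and a set $\mathcal P$ of primes of positive density with the following property. For each $p\in\mathcal P$ there is an absolute value satisfying* (2.4) *for which* (7.1) *holds, with*
$$d=mp,\qquad R=p^{-1/((m+1/2)p)},\qquad \Lambda=p^{1/(2m+1)},\qquad \|dh^*\|_R\le\Lambda^{-2}.$$

*Proof.* Write $Y_i=\prod_n(1-\beta_{in}t^n)$. Let $m$ be least such that $\beta_{im}\ne0$ for some $i\ge2$, and put $\gamma=\sum_{i\ge2}\alpha_i\beta_{im}$. Let $E$ be the Galois closure of $L$. The matrix $(\sigma_j\alpha_i)$ is invertible, so there is $\sigma\in\operatorname{Gal}(E/\mathbb Q)$ with
$$\xi=\sum_{i\ge2}(\alpha_i-\sigma\alpha_i)\beta_{im}\ne0.$$

Apply Lemma 2.3 to a sufficiently large ring $A$. It should contain $\mathcal O_E$, the $\beta_{in}$, the conjugates of the $\alpha_i$, the coefficients of $\rho$, and $1/\xi$. Use the primes $\mathfrak p$ of $E$ with Frobenius $\sigma^{-1}$. Let $\mathcal P$ be the set of sufficiently large rational primes below them, with $p\ge3m+2$ in particular. It has positive density by Chebotarev's theorem. For these absolute values,
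$$\gamma^p-\sum_{i\ge2}\alpha_i\beta_{im}^p\equiv\xi^p\not\equiv0$$
modulo the maximal ideal. Also $w\in\mathcal U_1$, so $\|G\|_1\le1$.

Write $h=\log Y_1+\log(1-\gamma t^m)+\sum_{N>m}c_Nt^N$. Expanding the logarithms shows that $|c_N|\le|N|^{-1}$, and that $|c_N|\le1$ unless $p\mid N$ and $N\ge mp$. Moreover $pc_{mp}\equiv\xi^p$. So $c=c_{mp}$ has $|c|=p$, which gives the stated value of $\Lambda$.

For $N\ne mp$ we have $|c_N|R^N\le|\pi|$. Indeed, this quantity is at most:

- $R^{m+1}$, if $|c_N|\le1$;
- $pR^{(m+1)p}=\Lambda^{-1}$, if $p\,\|\,N$ and $N\ge(m+1)p$;
- $p^eR^{p^e}\le1/p$, if $p^e\,\|\,N$ with $e\ge2$.

Hence $e^{h^*}\in\mathcal U_R$. Finally, $|h^*_N|\le|N|^{-1}$ gives $\|h^*\|_R\le pR^p=p\Lambda^{-2}$. $\square$

By (7.1) we have $u\notin\mathcal U_R$. Since $A$ may be enlarged at will, $u$ is not of finite type. This proves (D).

Now regard $j$ in (7.2) as a variable in the disc $|j|\le\Lambda^{1/2}$, with $n=a+jd$. There $\|jdh^*\|_R\le\Lambda^{-3/2}<|\pi|$. So $e^{-nh^*}=e^{-ah^*}e^{-jdh^*}$ and $1/n$ are power series in $j$ bounded by $1$. The term of index $s$ is therefore analytic and bounded by $R^{-a}\Lambda^{-s/2}$. Thus $\Phi_a$ is analytic on this disc and bounded by $p$.

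If the class of $a$ modulo $d$ meets $\mathcal N_f$, then $\Phi_a\ne0$ by Lemma 2.4. So $\Phi_a$ has finitely many zeros, which proves (i).

For (ii), put $Z(x)=|\mathcal Z_f\cap[1,x]|$. By (i), $Z(x)=o(x)$. Let $n\in\mathcal Z_f$ be prime to $p\in\mathcal P$, and let $n_0=a+j_0d$ be its least positive residue modulo $Wmp$.

Suppose $n_0\notin\mathcal Z_f$. Then (2.4) and (7.2) give $|\Phi_a(j_0)|\ge p^{-O(p)}$. On the other hand, if $\Phi_a$ has $N$ zeros in $|j|\le1$, dividing them out gives $|\Phi_a(j_0)|\le p\Lambda^{-N/2}$. So $N\ll p$. Summing over $a$, we obtain:

$(*)$ *Apart from $O(p^2)$ elements, $\mathcal Z_f$ occupies at most $1+Z(Wmp)$ classes modulo $p$.*

For large $p$ this is at most $p/2$ classes. Using the primes $p\le\frac12\log x$ in $\mathcal P$, the Chinese remainder theorem gives $Z(x)\ll x(\log x)^{-3}$.

Gallagher's larger sieve [9] says that a subset of $[1,x]$ occupying at most $\nu$ classes modulo each prime of a set with $\sum\log p\ge2\nu\log x$ has at most $2\nu$ elements. With $(*)$, and a suitable constant $C$, it gives
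$$Z(x)\ll P^3\qquad\text{whenever}\qquad P\ge C\,(1+Z(WmP))\log x.$$
Taking $P=\exp\sqrt{\log x}$ gives $Z(x)\ll x^{1/4}$. We may then take $P$ to be a large constant multiple of $(\log x)^{4/3}$, and (ii) follows. $\square$

## § 8. Proof of Theorem 3

We degenerate the uniformizing equation to Bessel's equation $\theta^2y=ty$. Put
$$\bar F=\sum_{n\ge0}\frac{t^n}{n!^2},\qquad \theta\bar h=\bar F^{-2}-1,\qquad\bar h(0)=0.$$

**Lemma 8.1.** *Let $k\ge1$, and let $P\ne0$ be a polynomial over a field of characteristic zero. Then $\bar\lambda(n)=[t^n]P\bar F^{k-2}e^{-n\bar h}$ is non-zero for all large $n$.*

*Proof.* The $\bar\lambda(n)$ are the coefficients of the non-constant series $P\bar F^k$ in the variable $te^{\bar h}$. So $\bar\lambda(a)\ne0$ for some $a\ge1$. We claim that, for every large prime $p$, we have $\bar\lambda(n)\ne0$ for all positive $n\equiv a\pmod p$.

By the first part of Lemma 2.3, choose an absolute value with $\|P\|_1\le1$ and $|\bar\lambda(a)|=1$. Take $d=p$, $c=\bar h_p$ and $R=p^{-11/(4p)}$. Since $p\bar h_p+2/p!^2$ is $p$-integral, we have $|c|=p^3$ and $\Lambda=p^{1/4}$.

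For $N<p$, the coefficient $\bar h_N$ is $p$-integral. For $N>p\ge29$, the inclusion $\bar F\in\mathcal U_{|\pi|^2}$ gives
$$|\bar h_N|R^N\le|N|^{-1}p^{-2N/(3p)}\le p^{-1/3}.$$
So (7.1) holds. The polynomial $b_a(x)$ has integral coefficients and $b_a(a)=\bar\lambda(a)$. Hence the first term of $\Phi_a(j)$ is a unit. The other terms are at most $R^{-a}\Lambda^{-1}$, which is less than $1$ for $p>11a$. This proves the claim.

In particular $\bar\lambda(a')\ne0$ for some $a'>a$, and the claim applies to $a'$ too. If $n>a'$ and $\bar\lambda(n)=0$, then all prime factors of $(n-a)(n-a')$ are bounded independently of $n$. By Pólya's theorem [16], this happens for only finitely many $n$. $\square$

It suffices to prove Theorem 3 on a small ball $U$ in Teichmüller space. Let $X_s$, $s\in U$, be the corresponding marked compact curves. Choose a local coordinate $t$ at the cusp which depends holomorphically on $s$. After multiplying $q$ by a constant, which does not affect vanishing, (2.2) and (2.3) hold in this coordinate.

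Forms of weight $k$ correspond to differentials $\rho\,(dt/t)^{k/2}$ with prescribed poles. Choose bases $\rho_{k,i}(s,t)$ of these spaces, holomorphic in $s$. Choose likewise a basis $\omega_i(s,t)(dt/t)^2$ of the quadratic differentials with at most simple poles at the marked points.

We use the following facts from Bers's theory [2]. The quasi-Fuchsian group uniformizing $X_s$ and the mirror image of $X_{s'}$ defines a projective connection $Q(s,s';t)$ on $X_s$. It is holomorphic in $s$, antiholomorphic in $s'$, and Fuchsian for $s'=s$. For fixed $s_0\in U$ we have
$$Q(s,s';t)=Q(s,s_0;t)+\sum_ic_i(s,s')\,\omega_i(s,t).$$
For each $s$, the map $s'\mapsto(c_i(s,s'))$ is the Bers embedding up to an affine change, and so is open.

It follows that the $c_i$ are algebraically independent over the holomorphic functions of $s$. Let $\mathcal R$ be the countable ring generated by the $t$-coefficients of $Q(s,s_0;t)$, of the $\omega_i$ and of all the $\rho_{k,i}$. A non-zero element of $\mathcal R[c_1,c_2,\dots]$ restricts to a non-zero real-analytic function on the diagonal $s'=s$. So for $s$ outside a set of measure zero, evaluation at $(s,s)$ is injective on this ring. Fix such an $s$.

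Since $2g+\nu\ge4$, the Riemann–Roch theorem gives a quadratic differential with a simple pole at our cusp. So we may assume $[t]\omega_1\ne0$. The number $c_1$ is transcendental over the field generated by $\mathcal R$ and the other $c_i$. Choose a non-archimedean absolute value on $\mathbb C$ which is trivial on that field and has $|c_1|>1$. Its residue field has characteristic zero.

Put $c=[t]Q$. Then $|c|=|c_1|$, and all coefficients of $Q$ are bounded by $|c|$. So $Q(t/c)$ reduces to $t$, and $F(t/c)$ and $h(t/c)$ reduce to $\bar F$ and $\bar h$.

Let $f$ be any non-zero form. Its series $\rho$ is a complex linear combination of the $\rho_{k,i}$, so it has bounded coefficients. Thus $b\rho(t/c)$ reduces to a non-zero polynomial $P$ for some $b\in\mathbb C^\times$. By (2.3), $bc^{-n}\lambda_f(n)$ reduces to $\bar\lambda(n)$. Lemma 8.1 completes the proof. $\square$
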